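\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\q}{\quad}
\newcommand{\bs}{\par\bigskip}
\newcommand{\ms}{\par\medskip}
\newcommand{\sk}{\par\smallskip}
\newcommand{\bsn}{\par\bigskip\noindent}
\newcommand{\msn}{\par\medskip\noindent}
\newcommand{\al}{\alpha}
\newcommand{\alt}{\widetilde{\alpha}}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\partial}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Th}{\widehat{T}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
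\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\begin{document}
\title[Minimal exponents and poles]{Minimal exponents and\\poles of Igusa zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} For an arbitrary polynomial over a number field, we prove that at almost all primes the nontrivial poles of its Igusa zeta functions have real part at most the largest root of its microlocal $b$-function. This is the bound predicted by the strong monodromy conjecture. It shows that exponential sums modulo $p^m$ decay in $m$ at the rate given by the minimal exponent. We deduce it from a vanishing theorem for the cohomology of jet spaces, whose proof uses the Thom-Sebastiani theorem, Morse theory for an action functional, and a maximum principle for stability conditions.
\end{abstract}
\maketitle
\centerline{\bf Introduction}
\bsn
Let $f$ be a non-constant polynomial in $n$ variables over a number field $F\subset\C$, and put $X:=f^{-1}(0)$. The {\it minimal exponent} $\alt_{f,x}$ at $x\in X(\C)$ is the negative of the largest root of the microlocal $b$-function $b_{f,x}(s)/(s+1)$. It is $+\infty$ at smooth points. It is also the first jumping coefficient of the microlocal multiplier ideals, and $\min\{1,\alt_{f,x}\}$ is the log canonical threshold, see \cite{Sa}, \cite[Section 2]{MSS}.
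\sk
Fix a closed subvariety $\Sigma\subset X$ defined over $F$ and meeting the critical locus of $f$, and set
$$\al:=\min\{\alt_{f,x}\mid x\in\Sigma(\C)\}.$$
For a $p$-adic field $L\supset F$ with residue field $\F_q$, a point $x\in\Sigma(\F_q)$, and a character $\chi$ of ${\mathcal O}_L^*$, the {\it Igusa zeta function} is
$$Z_x(s,\chi):=\int_{\{y\in{\mathcal O}_L^n\,\mid\,\overline{y}=x\}}\chi({\rm ac}\,f(y))\,|f(y)|^s\,dy,$$
where ${\rm ac}$ is the angular component, see \cite{Den}. Let $(m_i,\nu_i)$ be the numerical data of an embedded resolution of $X$. Thus $f$ and the Jacobian have multiplicities $m_i$ and $\nu_i-1$ along the $i$-th divisor. Our main result is the following.
\msn
{\bf Theorem~1.} {\it If the residue characteristic of $L$ is sufficiently large, then for all $x$ and $\chi$
$$(1-q^{-1-s})^{e}\prod_{\nu_i/m_i\ges\al}(1-q^{-\nu_i-m_is})\,Z_x(s,\chi)\in\C[q^{-s}],
\leqno(1)$$
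where $e=1$ if $\chi$ is trivial, and $e=0$ otherwise. In particular, apart from the simple poles coming from the first factor, every pole satisfies ${\rm Re}\,s\les-\al$.}
\ms
No assumption is made on the dimension or on the singularities. In the language of \cite{CMN}, {\it the motivic oscillation index is at least the minimal exponent}. We obtain the following consequences.
\msn
{\bf Corollary~1.} {\it {\rm(i)} Assume that $f$ has integer coefficients and has a critical point. Let $\al$ be the minimum of $\alt_{f-f(x),x}$ over $x\in\C^n$. For almost all primes $p$, there is $C_p>0$ with
$$\Bigl|\,p^{-mn}\sum_{y\in(\Z/p^m)^n}e^{2\pi if(y)/p^m}\Bigr|\les C_p\,m^{n-1}p^{-m\al}\q(m\ges1).
\leqno(2)$$
{\rm(ii)} Every pole other than $-1$ of the topological zeta function of $f$ is at most $-\min_{x\in X}\alt_{f,x}$.}
\ms
The strong monodromy conjecture \cite{Ig} asserts that the real part of each pole is a root of $b_f(s)$. Theorem~1 is its consequence for the largest nontrivial pole, which is the one governing exponential sums. For $\al\les1$ the theorem is classical, since all the $\nu_i/m_i$ are then at least $\al$. For rational singularities a resolution usually has divisors with $\nu_i/m_i<\al$, and the problem is to show that their contributions cancel. The best general bound we know of in the literature has ${\rm lct}(f,J_f^2)$ in place of $\al$, where $J_f$ is the Jacobian ideal, see \cite{CKM}. This number can be close to $\al/2$. The conjecture itself is known in special cases, for instance for curves and for weighted homogeneous isolated singularities, see \cite{Lo}, \cite{BBV}, \cite{NY}. We do not prove that the remaining poles are roots of $b_f(s)$, nor that $-\al$ is always a pole.
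\sk
Theorem~1 comes from a statement about jets. For $x\in X(\C)$ and $k\ges1$, let $f_k:\C^{nk}\to\C$ send $(a_1,\dots,a_k)$ to the coefficient of $t^k$ in $f(x+a_1t+\cdots+a_kt^k)$.
\msn
{\bf Theorem~2.} {\it For any non-constant complex polynomial $f$, any $x\in X$ and any $k\ges1$, we have}
$$H^j_c\bigl(\{\re f_k\ges0\},\F_2\bigr)=0\q\hbox{\it if}\q j>2n(k+1)-2k\,\alt_{f,x}.
\leqno(3)$$
\sk
The idea of studying the oscillation index through the cohomology of jet polynomials appears in \cite{NV}. For the proof of (3) we regard $\re f$ as a real polynomial in $2n$ variables. Its complexification is a Thom-Sebastiani sum, with minimal exponent $2\alt_{f,x}$. In the isolated singularity case, we show that the groups in (3) are direct summands of morphism spaces in the Fukaya-Seidel category of this sum. The degrees of those spaces are estimated by means of stability conditions whose central charges are oscillatory integrals. This gives (3) up to an error $o(k)$. A Steenrod square argument removes the error, and the exact bound then passes to non-isolated singularities.
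\sk
The link between jets and Floer theory is suggested by McLean's theorem on the log canonical threshold \cite{Mc} and by the arc-Floer conjecture of \cite{BBLN}, although neither is used. The action functional is the one underlying \cite{Ha}. Stability conditions with such central charges have long been expected (see \cite{Ta}), and the one-variable case is treated in \cite{BQS}, \cite{HKK}. We construct here the ones we need. The last step imitates Seidel's equivariant pair-of-pants product \cite{Se2}. The results quoted from symplectic topology are stated in (2.2) and in the proof of Lemma~(3.5).
\sk
Section 1 contains the maximum principle. Section 2 relates the minimal exponent to degrees in the Fukaya-Seidel category. Theorem~2 is proved in Section 3, and Theorem~1 in Section 4. Homology and Floer cohomology have coefficients in $\F_2$ unless otherwise stated.
\bs\bs
\vbox{\centerline{\bf 1. A maximum principle}
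\bsn
In this section we show that holomorphic families of stability conditions obey a maximum principle, and deduce an extension property of Hartogs type.}
\msn
{\bf 1.1.~Stability conditions.} Let $\D$ be a triangulated category generated by an exceptional collection, with finite-dimensional $\Hom^*$. Fix a norm on $K:=K_0(\D)$. A {\it stability condition} $\si=(Z,\Pc)$ is understood in the sense of \cite{Br}. We always require the support property: $\|E\|\les C|Z(E)|$ for all semistable $E$. The largest and smallest phases of an object $A$ are denoted by $\phi^{\pm}(A)$. We use the following facts, see \cite{Br}, \cite{Ba}.
\msn
(a) The space of stability conditions is Hausdorff. There is an absolute constant $\eta_0>0$ such that each $\si$ has a neighborhood mapped homeomorphically onto the set of $Z'$ with $\sup_E|Z'(E)/Z(E)-1|<\eta_0$, where $E$ runs over the $\si$-semistable objects.
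\msn
(b) Semistable objects have finite filtrations with stable factors. Stability of an object is an open condition, and $\phi^{\pm}(A)$ is continuous in $\si$, uniformly in $A$.
\msn
(c) Suppose that a bounded $t$-structure has a heart $\A$ of finite length, and that $Z$ maps its simple objects into $\{\pi\phi<\arg<\pi(\phi+1)\}$. Then there is a unique stability condition with central charge $Z$ and $\Pc(\phi,\phi+1]=\A$.
\ms
By (a), two continuous families over a connected space with the same central charges coincide as soon as they agree at one point.
\msn
{\bf Lemma~1.2.} {\it Let $\si_z$ be a continuous family over a compact set $\Omega\subset\C$. Let $W_z:K\to V$ be a nonzero continuous family of homomorphisms to a Hermitian space, $\chi:\Omega\to\R$ a continuous function, and $\kappa>0$. On the set of pairs with $E$ being $\si_z$-semistable, the function
$$\Psi(z,E):=\log\|W_z(E)\|-(1+\kappa)\log|Z_z(E)|+\chi(z)$$
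attains its maximum. If $(z,E)$ is a maximizing pair, then $z$ is a local maximum of $\Psi(\,\cdot\,,E)$ on $\Omega$.}
\msn
{\it Proof.} The constant in the support property is uniform on $\Omega$, so $\Psi\les C-\kappa\log\|E\|$. We may therefore take a maximizing sequence $(z_i,E_i)$ with $z_i\to z$ and with the class of $E_i$ constant. The Harder-Narasimhan factors of $E_i$ for $\si_z$ have phases in an interval of length $o(1)$. Their masses are thus bounded, and their classes lie in a finite set. For $i\gg0$ these phases must then coincide. Hence $E_i$ is $\si_z$-semistable, and the maximum is attained.
\sk
Let $E_l$ be the stable factors of a maximizing $E$. Since $|Z(E)|=\sum|Z(E_l)|$, the ratio $\|W\|/|Z|$ is at least as large for one of the $E_l$ as for $E$. If there were several factors, this one would have a larger value of $\Psi$. So $E$ is stable, and it remains so near $z$. This proves the lemma.
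\msn
{\bf Proposition~1.3.} {\it Let $\Delta\subset\C$ be a closed disk.
\sk\noindent
{\rm(i)} Let $\si_z$ be a continuous family over $\Delta$, and assume that $Z_z$ and $W_z:K\to\C$ are holomorphic in $z$. If $|W_z(E)|\les C|Z_z(E)|$ holds for all $\si_z$-semistable $E$ when $z\in\dd\Delta$, then it does so for every $z\in\Delta$.
\sk\noindent
{\rm(ii)} Let $Q$ be a connected manifold, possibly with boundary. Let $Z_{t,z}$ be continuous on $Q\times\Delta$ and holomorphic in $z$. A continuous family with these central charges over $(Q\times\dd\Delta)\cup(\{t_0\}\times\Delta)$ extends uniquely to $Q\times\Delta$.}
\msn
{\it Proof.} Apply Lemma~(1.2) with $\chi=\kappa|z|^2$. The function $\Psi(\,\cdot\,,E)$ is strictly subharmonic, so the maximum lies over $\dd\Delta$. Letting $\kappa\to0$, we get (i).
\sk
For (ii), consider the set of $t$ such that the family over $\{t\}\times\dd\Delta$ extends to the disk. Apply (i) to the coordinate functions of $K$. It shows that, for such $t$, the support constant on the disk is controlled by the one on the boundary, which is locally bounded on $Q$. By (1.1)(a), the extension then exists on a neighborhood of $t$ whose size is locally bounded below. So the set is open and closed, and (ii) follows.
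\msn
{\bf Lemma~1.4.} {\it Let $\si_t$ be a continuous path with $Z_t$ smooth. Assume that $\im\bigl(\dot Z_t(E)/Z_t(E)\bigr)\ges\pi c$ whenever $E$ is $\si_t$-semistable. Then $\phi_t^-(A)-ct$ is non-decreasing for any $A\ne0$.}
\msn
{\it Proof.} It is enough to bound the lower right derivative at a given $t$. Replacing $A$ by its last Harder-Narasimhan factor, we may assume it is $\si_t$-semistable, of phase $\phi$. For $t'>t$ near $t$, let $B$ be its last factor for $\si_{t'}$. Then $B$ is a quotient of $A$ in $\Pc_t(\phi-\frac12,\phi+\frac12]$, so $\arg Z_t(B)\ges\pi\phi$. The assumption and the support property give
$$\arg Z_{t'}(B)-\arg Z_t(B)\ges\pi c\,(t'-t)-O((t'-t)^2).$$
The lemma follows.
\bs\bs
\vbox{\centerline{\bf 2. Minimal exponents and the Fukaya-Seidel category}
\bsn
In this section we prove Theorem~(2.7), which says that a half turn shifts degrees on average by at least the minimal exponent.}
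\msn
{\bf 2.1.~A conical model.} Let $g$ be a polynomial on $\C^N$ ($N\ges2$) having an isolated critical point at $0$, with $g(0)=0$. Let $\mu$ be its Milnor number, and $\be:=\alt_{g,0}$. Set $\Theta:=\sum x_l\dd_lg$. On a punctured neighborhood of $0$ we have
$$|x|^2|\dd g|^2-|\Theta|^2+2\re(\overline{g}\,\Theta)>0,\q\q|g|\les C|x||\dd g|.
\leqno(2.1.1)$$
Indeed, consider a real analytic arc with $x=vt^p+\cdots$ and $\dd g=wt^{p'}+\cdots$, where $v,w\ne0$. Then $g=\frac p{p+p'}(v\cdot w)t^{p+p'}+\cdots$. The coefficient of $t^{2(p+p')}$ in the first expression is
$$|v|^2|w|^2-|v\cdot w|^2+\tfrac{2p}{p+p'}|v\cdot w|^2>0.$$
So (2.1.1) follows from the curve selection lemma.
\sk
Take $\rho>0$ small. Take a smooth function $\chi$ with $0\les\chi'\les1$, equal to the identity on $(-\infty,\log\rho]$ and constant on $[\log2\rho,\infty)$. Define
$$G(e^tu):=e^{2(t-\chi(t))}g(e^{\chi(t)}u)\q\q(|u|=1).$$
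Then $G=g$ for $|x|\les\rho$, and $G$ is positively homogeneous of degree $2$ for $|x|\ges2\rho$. The Poisson bracket of $\re G$ and $\im G$ is $|\dd G|^2-|\overline\dd G|^2$, and it depends affinely on the radial derivative. It is therefore a positive multiple of the value at $e^{\chi(t)}u$ of
$$|x|^2|\dd g|^2+(1-\chi')\bigl(2\re(\overline{g}\,\Theta)-|\Theta|^2\bigr).$$
By (2.1.1) and homogeneity, $0$ is the only zero of $dG$, and we have on $\C^N$
$$|\dd G|^2-|\overline\dd G|^2\ges c\,|dG|^2,\q\q|G|\les C|x||dG|.
\leqno(2.1.2)$$
\sk
Let $S$ be a sufficiently small ball about $0$ in the space of polynomials of degree at most $4\mu$. For $s\in S$, set $g_s:=g+s$. Let $G_s$ be $G$ plus the product of $s$ with a fixed cutoff function, equal to $1$ on $\{|x|\les\rho/2\}$ and supported in $\{|x|<\rho\}$. By critical points of $g_s$ we mean those near $0$. If they are nondegenerate, we call $s$ {\it Morse}. In this case $G_s$ is a symplectic Lefschetz fibration, inducing the Milnor fibration of $g$ on the sphere at infinity. The other $s$ form a hypersurface, the {\it caustic}. At its generic points the critical values are distinct, and exactly one critical point is degenerate, of type $A_2$.
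\msn
{\bf 2.2.~The category.} Set $U_\te:=\{\re(e^{i\te}G)>0\}$. By a {\it brane} we mean an exact Lagrangian submanifold of $\C^N$, conical at infinity, together with a grading. The latter is a continuous real function $\vt$ on it such that $e^{-i\pi\vt}dx_1{\wedge}\cdots{\wedge}dx_N$ is real. It determines an orientation. A brane {\it ends in} $U_\te$ if it lies in $U_\te$ outside a compact set.
\sk
The Hamiltonian $\re(e^{i\te}G)$ is positive on $U_\te$. Along its flow $\im(e^{i\te}G)$ is monotone, with speed at least $c|x|^2$ for large $x$, by (2.1.2). So, on the sphere at infinity, this flow pushes $U_\te$ into a compact part of one of the two pages of the Milnor fibration bounding $U_\te$. Let $\W_\te$ be the derived partially wrapped Fukaya category of $\C^N$, stopped at this truncated page. This is the {\it Fukaya-Seidel category} of $g$. Passing to the opposite category if necessary, we assume that the shift $[1]$ adds $1$ to the grading.
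\sk
Let $s$ be Morse, with critical points $x_j$ and critical values $u_j$, and put $v_j:=e^{i\te}u_j$. We call $(s,\te)$ {\it regular} if distinct $v_j$ have distinct imaginary parts. The Lefschetz thimbles of $G_s$ over the rays $u_j+e^{-i\te}\R_{\ges0}$, made conical at infinity, are then called the {\it straight thimbles}. We use the following standard properties, see \cite{GPS1}, \cite{GPS2} and \cite[Part III]{Se1}. (For the passage from holomorphic to abstract Lefschetz fibrations, see \cite{GP}.)
\msn
(a) {\it Invariance.} The $\W_\te$ form a local system of triangulated categories on $\R/2\pi\Z$. An isotopy of branes $A_t$ ending in $U_{\te(t)}$ is a parallel family of objects.
\msn
(b) {\it Morphisms.} Branes $A$ and $B$ ending in $U_\te$ and $U_{\te+\pi}$ respectively are objects of $\W_\te$. Their ordinary Floer cohomology is $\Hom^*(A,B)$ or $\Hom^*(B,A)$, the order depending only on conventions. (The above flow is a cofinal wrapping of $A$ which never meets $B$ at infinity.)
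\msn
(c) {\it Generation.} For regular $(s,\te)$, the straight thimbles, ordered monotonically by $\im v_j$, form a full exceptional collection. The direction of the ordering is independent of $(s,\te)$. The morphisms in the allowed direction are the Floer cohomology of the vanishing cycles. In particular, they vanish for disjoint vanishing cycles, and have rank one for the two thimbles born at a point of type $A_2$.
\ms
We write $\vt(E)$ for the value of the grading of a straight thimble at its critical point $x_j$. The Hessian of $e^{i\te}g_s$ is real and positive on the tangent space there, so
$$2\pi\vt(E)\equiv-N\te-\arg\det\Hess\,g_s(x_j)\mod2\pi.
\leqno(2.2.1)$$
The next lemma fixes all the signs that we need.
\msn
{\bf Lemma~2.3.} {\it {\rm(i)} Suppose that, along a generic path of parameters, the ray of $u_j$ sweeps across $u_i$. Let $E_j$, $E'_j$ be the straight thimbles of $x_j$ before and after, with $\vt$ varying continuously. Then $E'_j\cong E_j$ modulo the subcategory generated by the thimble $E_i$ of $x_i$.
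\sk\noindent
{\rm(ii)} In $(2.2)${\rm(c)}, morphisms go from larger to smaller $\im v_j$. Near a generic point of the caustic, let $(P_0,P_1)$ be the two merging straight thimbles, graded so that $\Hom^0(P_0,P_1)\ne0$. Then $\vt(P_1)-\vt(P_0)$ is close to $\frac12$.}
\msn
{\it Proof.} The other members of the collection do not change, so $E_j,E_i$ and $E'_j,E_i$ generate the same subcategory. Hence $E'_j\cong E_j[e]$ modulo $E_i$ for some $e\in\Z$. The thimble $B$ of $x_j$ over the opposite ray is disjoint from $E_i$. It meets $E_j$ and $E'_j$ only at $x_j$, transversally and with the same index. By (2.2)(b) we get $e=0$, and (i) follows.
\sk
For (ii), define $P_l$ ($l\in\Z$) by the triangles $P_{l-1}\to P_l\to P_{l+1}\to P_{l-1}[1]$, so that $P_{l+3}=P_l[1]$. Go once around the caustic along a small loop, with $\te$ fixed and generic. The difference $v_1-v_0$ of the two critical values turns by $\pm3\pi$. So there are three crossings, and they change the two thimbles alternately. Choose the direction in which $P_0$ changes first. By (i), the pair is transformed as follows:
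$$(P_0,P_1)\mapsto(P_2[-1],P_1)\mapsto(P_2[-1],P_0)\mapsto(P_1[-1],P_0).$$
The sum of the two values of $\vt$ thus changes by $-1$. On the other hand, each Hessian determinant turns by about $\pi$ along a counterclockwise loop. By (2.2.1), each $\vt$ then changes by about $-\frac12$. So our loop is counterclockwise, and $\vt(P_0)$ is close to $\vt(P_1)-\frac12$. The first crossing occurs when $v_1-v_0$ is positive real. Hence $\im v_1<\im v_0$ at the start, and (ii) is proved.
\msn
{\bf 2.4.~Oscillatory integrals.} Fix $0<\delta\ll\rho$, and take $S$ so small that $|u_j|\ll\delta$. Let $Y_s:=\{|x|\les\rho/2,\ |g_s|\les\delta\}$ be the Milnor tube. Euler characteristics of Floer groups are intersection numbers, and thimbles over opposite rays form dual bases. So the oriented thimbles give an isomorphism of local systems on $S\times\R/2\pi\Z$:
$$K_0(\W_\te)\cong H_N\bigl(Y_s,\,Y_s\cap g_s^{-1}(\delta e^{-i\te});\,\Z\bigr).$$
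For $\la=re^{i\te}$ and a polynomial $h$, put
$$Z^h_{s,\la}(E):=\int_{[E]}h\,e^{-\la g_s}\,dx_1{\wedge}\cdots{\wedge}dx_N,\q\q Z_{s,\la}:=Z^1_{s,\la}.$$
These are holomorphic in $s$. For a straight thimble $E_j$, Laplace's method gives as $r\to\infty$
$$Z^h_{s,\la}(E_j)=\frac{(2\pi/r)^{N/2}\,e^{-r\,{\rm Re}\,v_j}}{|\det\Hess\,g_s(x_j)|^{1/2}}\,e^{i\pi\phi_j}\bigl(h(x_j)+o(1)\bigr),\q\phi_j:=\vt(E_j)-\tfrac r\pi\,\im v_j.
\leqno(2.4.1)$$
This holds locally uniformly, also for slightly tilted rays, where $\vt(E_j)$ is continued by (2.2.1).
\msn
{\bf Lemma~2.5.} {\it Fix a compact set of Morse parameters. For $s$ in this set and $r\gg0$, there is a continuous family of stability conditions $\si_{s,\la}$ on $\W_\te$ with central charges $Z_{s,\la}$, and with the following properties.
\sk\noindent
{\rm(i)} At a given regular $(s,\te)$ and for $r\gg0$, the straight thimbles are stable of phases $\phi_j+o(1)$.
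\sk\noindent
{\rm(ii)} We have $|Z^h_{s,\la}(E)|\les C_h|Z_{s,\la}(E)|$ for semistable $E$, with $C_h$ independent of $s,\la$.}
\msn
{\it Proof.} We first work on a small convex neighborhood of a point $(s_0,\te_0)\in S\times\R$ with $s_0$ Morse. Number the critical points by decreasing $\im v_j$ at this point, and break ties by decreasing $\re v_j$. Those with the same $\im v_j$ form a {\it row}. Let $E_1,\dots,E_\mu$ be the straight thimbles at $(s_0,\te_0+\ep)$ for $0<\ep\ll1$. They form an exceptional collection in this order. Put $\D_j:=\langle E_1,\dots,E_j\rangle$.
\sk
At a crossing within the neighborhood, either a thimble is changed modulo one of smaller index, or the two critical values coincide at $s_0$. In the latter case the thimbles are orthogonal, and nothing changes. So, by Lemma~(2.3)(i), the straight thimbles at any regular point of the neighborhood define the same filtration $\D_j$, and the same generators $E_j$ of $\D_j/\D_{j-1}$.
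\sk
Call $\phi\in\R$ {\it admissible} if its distance from each $\phi_j+\Z$ exceeds $1/4\mu$. Choose $l_j\in\Z$ with $\phi<\phi_j+l_j<\phi+1$, and put $F_j:=E_j[l_j]$. Glue the $t$-structures on the $\D_j/\D_{j-1}$ whose hearts are generated by the $F_j$, see \cite[1.4]{BBD}. We obtain a heart $\A_\phi$ of finite length. Its $j$-th simple object $S_j$ is the intermediate extension of $F_j$. It is obtained by starting with $Y=F_j$ and, for $i=j-1,\dots,1$ in turn, replacing $Y$ by the cone of
$$\textstyle\bigoplus_{l\ges0}\,\Hom(F_i[l],Y)\otimes F_i[l]\to Y.$$
Whatever the integers $l_i$ are, only finitely many objects $Y[-l_j]$ can occur here. If $i$ lies in an earlier row, then $l_i-l_j\to+\infty$ as $r\to\infty$, so this step does nothing. The same holds if $u_i=u_j$ at $s_0$, by orthogonality. Hence $[S_j]-[F_j]$ is a bounded combination of classes $[E_i]$ with $\re v_i>\re v_j$ at $(s_0,\te_0)$. Their integrals are exponentially smaller. Thus (2.4.1) holds for $S_j$, with $\phi_j+l_j$ in place of $\phi_j$.
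\sk
By (1.1)(c) we get a stability condition with $\Pc(\phi,\phi+1]=\A_\phi$. The $Z(S_j)$ lie in a sector of fixed angle less than $\pi$. This gives the inequality (ii) for all objects of $\A_\phi$, and hence for all semistable objects.
\sk
The result is independent of $\phi$. Indeed, let $\phi<\phi'<\phi+1$ be admissible. There is a torsion pair $({\mathcal T},{\mathcal F})$ in $\A_\phi$ whose tilt is $\A_{\phi'}$. Since $Z$ maps both hearts into their half-planes, the nonzero objects of ${\mathcal T}$ have phase $>\phi'$, and those of ${\mathcal F}$ have phase $<\phi'$. As ${\mathcal T}$ is closed under quotients and ${\mathcal F}$ under subobjects, the same holds for their Harder-Narasimhan factors. So $\A_{\phi'}=\Pc(\phi',\phi'+1]$, as required. Continuity follows, since $\A_\phi$ is locally constant in the parameters.
\sk
At a regular point and for $r\gg0$, the shifted straight thimbles have morphisms only in large positive degrees. They are therefore the simple objects of a heart. Each $\D_j$ is generated by some of them, so this heart is $\A_\phi$ by \cite[1.4.12]{BBD}. This proves (i). It also shows that the families constructed on two convex neighborhoods agree at a point of their intersection, and hence on all of it. Taking a finite cover, we obtain the lemma.
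\msn
{\bf Lemma~2.6.} {\it Let $\Delta'\subset S$ be a small holomorphic disk transversal to the caustic at a generic point, and fix a generic $\te$. For $r\gg0$, the family of Lemma~$(2.5)$ over $\dd\Delta'$ extends over $\Delta'$.}
\msn
{\it Proof.} Here $\te$ is chosen so that the critical values at the center have distinct $\im v_j$, and $\Delta'$ is then taken small. In suitable local coordinates, with $z$ a coordinate on $\Delta'$,
$$g_s=u(z)+y_1^3/3-zy_1+y_2^2+\cdots+y_N^2.$$
Put $w:=\la^{2/3}z$, and
$$A_l(w):=e^{\pi il/3}{\rm Ai}(e^{-2\pi il/3}w),\q\Gamma_l:=\bigl\{\tfrac{2\pi l}3\les\arg w\les\tfrac{2\pi(l+1)}3\bigr\}.$$
Then $A_l=A_{l-1}+A_{l+1}$, and $A_l$, $A_{l+1}$ have no zeros in $\Gamma_l$. The harmonic function $d_l:=\frac1\pi\arg(A_{l+1}/A_l)$ on $\Gamma_l$ is normalized by $d_l(0)=\frac13$. We have $2A_{\pm1}={\rm Ai}\pm i\,{\rm Bi}$, and ${\rm Bi}\ges\sqrt3\,{\rm Ai}>0$ on $\R_{\ges0}$. So $\frac13\les d_l<\frac12$ on $\dd\Gamma_l$. At infinity, $d_0=\frac12+\frac4{3\pi}\im w^{3/2}+o(1)$. Hence $d_l\ges\frac13$ throughout $\Gamma_l$, by the minimum principle.
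\sk
Take the point of $\dd\Delta'$ with $\arg w=\pi/3$, and define the $P_l$ there as in Lemma~(2.3). The uniform asymptotic expansion of \cite{CFU} gives, for $w\in\Gamma_l$ and $j=l,l+1$,
$$Z(P_j)=c\,\la^{1/6-N/2}e^{-\la u(z)}A_j(w)\bigl(1+O(|z|^{1/2}+r^{-1/3})\bigr)\q\q(c\ne0).$$
Here we use $|A'_j/A_j|\les C(1+|w|^{1/2})$ on $\Gamma_l$. The relative sign is the correct one by Lemma~(2.3)(ii). That lemma shows more precisely that, at the chosen point, the phases $\phi_0,\phi_1$ of (2.4.1) differ by $d_0$ up to a small error.
\sk
Starting from this point, we thus get continuous phases of $Z(P_l)$, $Z(P_{l+1})$ over $\Gamma_l$, whose difference is close to $d_l$ and hence positive. There is a unique stability condition on $\langle P_0,P_1\rangle\cong D^b(A_2)$ for which $P_l$, $P_{l+1}$ are stable with these phases. Over $\Gamma_l\cap\Gamma_{l+1}$ the two consecutive differences lie in $(0,1)$. So $P_l,P_{l+1},P_{l+2}$ are all stable there, and the two definitions agree. Since $P_{l+3}=P_l[1]$, we get a continuous family over $\Delta'$.
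\sk
Finally, declare the remaining straight thimbles to be stable, with phases $\phi_j+o(1)$. There are finitely many stable objects up to shift. By Lemma~(2.3)(ii), a nonzero morphism between stable objects of different semiorthogonal components raises the phase by more than $2$ when $r\gg0$. So the filtration of an object by semistable objects of the components can be reordered into a Harder-Narasimhan filtration. This gives a continuous family on $\W_\te$. It agrees with the family of Lemma~(2.5) at the chosen point, and hence on $\dd\Delta'$. The lemma is proved.
\msn
{\bf Theorem~2.7.} {\it Let $A\in\W_{\te_0}$, $B\in\W_{\te_1}$ and $\ep>0$. For $k\ges0$ with $\te_0-k\pi\equiv\te_1\bmod2\pi$, let $A_k$ be the parallel transport of $A$ from $\te_0$ to $\te_0-k\pi$. There is a constant $C$, independent of $k$, such that}
$$\Hom^j(A_k,B)=\Hom^j(B,A_k)=0\q\hbox{\it if}\q|j|<(\be-\ep)k-C.$$
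\msn
{\it Proof.} We first extend the stability conditions to $s=0$. Let $\Delta\subset S$ be a small disk centered at $0$ in a generic line. Choose a small generic $s_1\in S$. Then the circles $\dd\Delta+ts_1$ ($0\les t\les1$) are Morse, and $\Delta+s_1$ meets the caustic transversally at generic points. For one generic $\te$ and $r\gg0$, Lemmas~(2.5--6) give a family over $\Delta+s_1$. Apply Proposition~(1.3)(ii), first with the parameter $t$, and then with the parameter $\log\la$. We get $\si_{s,\la}$ for all $s\in\Delta$ and $|\la|\ges r_0$. By uniqueness it is $2\pi$-periodic in $\te$, as a section of the local system. By Proposition~(1.3)(i), the inequalities of Lemma~(2.5)(ii) hold at $s=0$.
\sk
At $s=0$ there are asymptotic expansions, locally uniform in $\te$,
$$Z^h_{0,\la}(E)\sim\sum_{b\ges\be}\,\sum_{0\les j<N}c^h_{b,j}(E)\,\la^{-b}(\log\la)^j,
\leqno(2.7.1)$$
where $b$ runs over a discrete set of rational numbers. Moreover, for suitable $h_1,\dots,h_\mu$, the determinant of these expansions on a basis of $K_0$ is nonzero, see \cite{AGV}, \cite{Ma}. (The condition $b\ges\be$ is the point where the minimal exponent enters.) By Cramer's rule and Lemma~(2.5)(ii), there is $b_0\ges\be$ with
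$$\|E\|\les Cr^{b_0}|Z_{0,\la}(E)|\q\q(E\hbox{ semistable},\ 0\les\te\les2\pi).
\leqno(2.7.2)$$
So, by (1.1)(a), we may deform $Z_{0,\la}$ to the sum of the terms of (2.7.1) with $b\les b_0+1$. Writing $\la=e^\tau$, we get a continuous periodic family $\si_\tau$ for $\re\tau\ges\tau_0$, still satisfying (2.7.2).
\sk
Trivialize the local system on this half-plane. The central charge of $E$ is now a function $v^E(\tau)$ in the finite-dimensional space $V$ spanned by the $\tau^je^{-b\tau}$ with $\be\les b\les b_0+1$ and $j<N$. For $v\in V$ put $v_\tau:=v(\tau+\cdot\,)\in V$. We claim that, for $\re\tau_1\gg0$,
$$\re\bigl((v^E)'(\tau_1)/v^E(\tau_1)\bigr)\les-\be+\ep\q\hbox{if $E$ is $\si_{\tau_1}$-semistable.}
\leqno(2.7.3)$$
\sk
Put $M:=b_0+2$. Choose a Hermitian norm on $V$ with
$$\|v\|\ges|v'(0)+Mv(0)|,\q\q\|e^{-b\tau}\|<M-\be+\ep\q\hbox{for all }b.$$
(Add a small positive definite form to $|v'(0)+Mv(0)|^2$.) The Laplacian of $\log\|v_\tau\|$ at $\tau=0$ is
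$$2\bigl(\|v'\|^2\|v\|^2-|\langle v',v\rangle|^2\bigr)/\|v\|^4.$$
This continuous function on ${\mathbb P}(V)$ vanishes only at the eigenvectors $e^{-b\tau}$ of $d/d\tau$. So there is $\eta>0$ such that $\|v\|\les(M-\be+\ep)|v(0)|$ wherever it is at most $4\eta$. For $0<\kappa\les1$, consider on semistable pairs
$$\Psi(\tau,E):=\log\|v^E_\tau\|-(1+\kappa)\log|v^E(\tau)|-\eta|\tau-\tau_1|^2.$$
By (2.7.2) and periodicity, both $\log\|v^E_\tau\|-\log|v^E(\tau)|$ and $-\log|v^E(\tau)|$ are at most $C\re\tau$. Hence $\Psi\to-\infty$ as $|\tau|\to\infty$, and Lemma~(1.2) applies.
\sk
If the maximum lies on $\re\tau=\tau_0$, its value is less than $\log(M-\be)$, provided $\re\tau_1\gg0$. Otherwise the Laplacian of $\log\|v^E_\tau\|$ is at most $4\eta$ at the maximum. The maximal value is then at most
$$\log(M-\be+\ep)+\sup_\tau\bigl(\kappa\,C\re\tau-\eta|\tau-\tau_1|^2\bigr).$$
Letting $\kappa\to0$, we get $\|v^E_{\tau_1}\|\les(M-\be+\ep)|v^E(\tau_1)|$ for all $\si_{\tau_1}$-semistable $E$. This implies (2.7.3).
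\sk
Now fix $\re\tau\gg0$, and let $\te=\im\tau$ decrease. By (2.7.3) and Lemma~(1.4),
$$\phi^-(A_k)\ges\phi^-(A)+(\be-\ep)k.$$
By periodicity, the stability condition on $\W_{\te_1}$ used here is independent of $k$. Thus $\Hom(A_k,B[j])=0$ for $j<(\be-\ep)k-C$. The assertion in the other order follows by Serre duality, since a category with a full exceptional collection has a Serre functor. This finishes the proof of Theorem~(2.7).
\bs\bs
\vbox{\centerline{\bf 3. Cohomology of jet spaces}
\bsn
In this section we prove a real version of Theorem~2 for isolated singularities, and deduce the general case from it.}
\msn
Let $g$ be as in (2.1), now with {\it real} coefficients. Then $G$ is real on $\Lambda:=\R^N$. Let $J_k$ be the space of polynomials $b(t)=\sum_{j=0}^ka_jt^j$ with $a_j\in\R^N$ and with $a_0$ in a small open ball about $0$. Let $g_k(b)$ be the coefficient of $t^k$ in $g(b(t))$, and put $J_k^-:=\{g_k<0\}$. We assume $k\ges1$. For $a_0\ne0$, the condition $g_k\ges0$ defines a closed half-space in the variable $a_k$, which has no compactly supported cohomology. So Poincar\'e duality gives
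$$H_i(J_k,J_k^-)\cong H_c^{N(k+1)-i}\bigl(\{a_0=0,\ g_k\ges0\}\bigr).
\leqno(3.0.1)$$
\msn
{\bf Theorem~3.1.} {\it We have $H_i(J_k,J_k^-)=0$ for $i<\be k$.}
\msn
{\bf 3.2.~The action functional.} Fix $k$. Consider paths $x:[0,\pi]\to\C^N$ of class $H^1$ with both ends in $\Lambda$. We write $x=\sum_{j\in\Z}a_je^{ij\te}$ with $a_j\in\R^N$, and use the $L^2$ norm $\|x\|^2=\sum|a_j|^2$. The {\it low modes} are those with $0\les j\les k$. Let $\Pi$ be the projection onto them, and $D:=-i\,d/d\te$. Put
$$H_\te:=\re(e^{-ik\te}G),\q H'_\te:=\im(e^{-ik\te}G),\q W(x):=\frac1\pi\int_0^\pi H_\te(x(\te))\,d\te,$$
$$T_{\la,t}(x):=\tfrac12\langle(D-tD\Pi)x,x\rangle+\la W(x)\q\q(\la>0,\ 0\les t\les1).$$
Set $\xi:=-i\nabla H'_\te(x)$. It equals $\nabla W$ if the path stays in the region where $G=g$. We have $\dd_\te H'=-kH$, and $H'$ vanishes at both ends of the path. Integration by parts and (2.1.2) therefore give
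$$\langle Dx,\xi\rangle=kW(x),\q\q\langle\nabla W,\xi\rangle\ges c\|dG(x)\|^2.
\leqno(3.2.1)$$
Pairing $\nabla T_{\la,t}$ with $\xi$, and using (2.1.2) again, we get
$$\|\nabla T_{\la,t}(x)\|\ges c\la\|dG(x)\|-Ck\|x\|.
\leqno(3.2.2)$$
For each $\rho'>0$, the ratio $\|dG(x)\|/\|x\|$ is bounded below on $\{\|x\|\ges\rho'\}$. So $\|\nabla T_{\la,t}(x)\|\ges\|x\|$ there if $\la\gg0$. At a critical point, (3.2.2) and the equation $\nabla T_{\la,t}=0$ give $\|Dx\|\les Ck\|x\|$. Thus {\it the critical points tend to $0$ in $H^1$ as $\la\to\infty$}, uniformly in $t$. Fix $\la_0$ such that, for $\la\ges\la_0$, the gradient estimate holds with $\rho'=1$ and all critical paths lie in $\{|x|<\rho\}$.
\sk
The Hessian of $H_\te$ is bounded. So, for $\la$ in a bounded interval and $M\gg0$, the equations $\dd T/\dd a_j=0$ ($|j|>M$) have a unique solution in terms of the other modes, see \cite{CZ}. Substituting it, we get a smooth function $\Th_{\la,t}$ on the space $V_M$ of modes $|j|\les M$. It has the same critical points and the same gradient estimate, and it is real analytic near its critical points. Also, its derivatives in $\la$ and $t$ grow at most quadratically. Therefore
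$$I_i:=H_{i+NM}\bigl(V_M,\{\Th_{\la,t}\les-R\}\bigr)\q\q(R\gg0)$$
is independent of $t$ and of $\la\ges\la_0$ in the given interval. Below, $M$ is taken large enough for the finitely many constructions involved.
\msn
{\bf Lemma~3.3.} {\it The origin is an isolated critical point of $\Th_{\la_0,1}$, and $I_i$ is its local homology group in degree $i+NM$.}
\msn
{\it Proof.} Write $T_\la:=T_{\la,1}$, and let $\sum'$ denote summation over $j<0$ and $j>k$. At a critical point, pair $\nabla T_\la=0$ with $Dx$. By (3.2.1) we get
$$\la W=-\frac1k\,{\sum}'j^2|a_j|^2,\q\q T_\la={\sum}'\Bigl(\frac j2-\frac{j^2}k\Bigr)|a_j|^2\les\frac\la2\,W\les0.
\leqno(3.3.1)$$
If $T_\la=0$, then only low modes occur. In that case $\nabla W=0$, and so $x=0$. At every other critical point we have
$$T_\la<0,\q\q\dd_\la T_\la=W<0,\q\q|\la\,\dd_\la T_\la|\les2|T_\la|.$$
Along an analytic arc of critical points, $dT_\la=W\,d\la$. By the last inequality, a nonzero critical value cannot tend to $0$ along such an arc. By curve selection, the nonzero critical values are therefore bounded away from $0$ when $\la$ stays in a compact interval.
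\sk
Choose $\eta>0$ such that $T_{\la_0}$ has no critical value in $[-\eta,0)$. By (3.3.1) and (3.2), there is $\la_1>\la_0$ such that all critical values of $T_{\la_1}$ exceed $-\eta$. Choose $\eta'\in(0,\eta)$ and $R\gg0$ such that $-\eta'$ and $-R$ are regular values for all $\la\in[\la_0,\la_1]$.
\sk
There is an isotopy of $V_M$, parametrized by $\la$, which follows the sublevel sets of $\Th_\la$ at $-\eta'$ and $-R$, and carries the sublevel set at $-\eta$ into the later ones. Indeed, we can take the vector field $-u\nabla\Th_\la/\|\nabla\Th_\la\|^2$, with $u=\dd_\la\Th_\la$ near the first two levels and $u=\max(\dd_\la\Th_\la,0)$ near the third. The latter function vanishes near the critical points on that level, and the field has linear growth.
\sk
Denote sublevel sets by superscripts. It follows that the isomorphism
$$H_*(\Th_{\la_0}^{-\eta},\Th_{\la_0}^{-R})\to H_*(\Th_{\la_0}^{-\eta'},\Th_{\la_0}^{-R})$$
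factors through $H_*(\Th_{\la_1}^{-\eta},\Th_{\la_1}^{-R})=0$. Hence $I_i=H_{i+NM}(V_M,\Th_{\la_0}^{-\eta})$. The origin is the only critical point above the level $-\eta$, so the lemma follows.
\msn
{\bf Lemma~3.4.} {\it The group $H_i(J_k,J_k^-)$ is a direct summand of $I_i$.}
\msn
{\it Proof.} Put $T:=T_{\la_0,1}$. Write $x=x_-+b+x_+$, according as $j<0$, $0\les j\les k$ or $j>k$. The Hessian of $W$ at $0$ couples the mode $j$ only with the mode $k-j$. So, near $0$ in $H^1$, the function $T$ is strictly concave in $x_-$ and strictly convex in $x_+$. Let $T^\flat(b)$ be its value at the saddle point in these variables. By the Morse lemma with parameters, $\Th_{\la_0,1}$ is locally the sum of the analytic function $T^\flat$ and a nondegenerate quadratic form of index $NM$. By Lemma~(3.3) we get, for a small ball ${\mathcal B}$ in the space of low modes,
$$I_i=H_i({\mathcal B},\{T^\flat<0\}).$$
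\sk
Let $y(b)$ be the part of $\nabla W(b)$ with negative modes. Its $j$-th component is the coefficient of $t^{k-j}$ in $\dd g(b(t))$. We have $W(b+x_+)=g_k(b)$. Comparing the saddle value with the values at $x_-=0$ and at $x_+=0$, we obtain
$$g_k(b)\les T^\flat(b)/\la_0\les g_k(b)+C\|y(b)\|^2.$$
So there are inclusions of subsets of ${\mathcal B}$:
$$\{g_k+C\|y\|^2<0\}\subset\{T^\flat<0\}\subset\{g_k<0\}.$$
The substitution $b(t)\mapsto b(ut)$, for $0<u\les1$, multiplies $g_k$ by $u^k$, and $\|y\|^2$ by at most $u^{2k+2}$. It preserves the first and third sets, and for small $u$ it moves any compact subset of the third into the first. Hence the composite inclusion induces an isomorphism in homology. The same substitution shows that $H_*({\mathcal B},\{g_k<0\})=H_*(J_k,J_k^-)$. The lemma follows.
\msn
{\bf Lemma~3.5.} {\it For $\ep>0$ there is $C$, independent of $k$, with $I_i=0$ for $0\les i<(\be-\ep)k-C$.}
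\msn
{\it Proof.} We now use $T_{\la_0,0}$. This is the action functional of the Hamiltonian flow $\psi_\te$ given by $\dot x=-i\la_0\nabla H_\te(x)$. Its critical points are the chords from $\Lambda$ to $\Lambda$. Along the flow we have, for $|x|\ges2\rho$ and $\la_0$ large,
$$\frac d{d\te}H'_\te(x)=-kH_\te-\la_0\bigl(|\dd G|^2-|\overline\dd G|^2\bigr)<0.
\leqno(3.5.1)$$
Grade $\Lambda$ by $0$, and its images under isotopies by continuity. We claim that
$$I_i\cong HF^{\pm i+e}(\psi_\pi\Lambda,\Lambda),
\leqno(3.5.2)$$
where the sign and $e$ depend only on $N$ and on conventions.
\sk
We use the theorem of Viterbo and Milinkovi\'c-Oh \cite{Vi2}, \cite{MO}. It concerns a compactly supported Hamiltonian deformation of the zero section of a cotangent bundle. In any window of actions with regular end points, it identifies the Floer homology with the zero section and the relative homology of the sublevel sets of a generating function quadratic at infinity. Here the degree is shifted by the index of the quadratic form. The reduced action functional may be used as this function, see \cite{Vi1}. Indeed, allowing the paths to end on $\Lambda+ip$ and adding $\langle p,q\rangle$ gives a generating function over the base $q\in\R^N$. After a change of $q$, it is the sum of $\Th$ and a nondegenerate quadratic form in $(p,q)$.
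\sk
To apply this theorem, replace $\la_0H_\te$ by
$$\chi_1(|x|/R)\,\la_0H_\te+\ep'R^2\chi_2(|x|/R).$$
Here $\chi_1$ is $1$ on $[0,1]$ and $0$ on $[2,\infty)$, while $\chi_2$ is $0$ on $[0,\delta']$ and $1$ on $[2\delta',\infty)$. This Hamiltonian is constant outside a compact set, and its Hessian is bounded independently of $R$. Along a trajectory $|x|$ changes by a bounded factor. So, for small $\delta'$, no trajectory meets both $\{|x|\les2\delta'R\}$ and $\{|x|\ges R\}$. For small $\ep'$, the chords are then the old ones, together with new ones meeting $\{|x|\ges R\}$.
\sk
By scaling, the new chords have actions $R^2(c+\ep')$, where $c$ lies in a fixed compact set. This set has measure zero by Sard's theorem, and we fix $\ep'$ with $-\ep'$ outside it. For $R\gg0$ the window $[-R,R]$ then contains exactly the old chords. A gradient line or a holomorphic strip joining old chords and reaching the modified region would have energy at least $cR^2$. This follows from the gradient estimate of (3.2) in the first case, and from the monotonicity lemma in the second. So the two homologies in this window are those of the unmodified problem, and (3.5.2) follows.
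\sk
Let $A$ be a small forward push of $\Lambda$ by the flow of $H_0$, and $B$ a small backward push by the flow of $H_\pi$. These branes end in
$$\{H'_0<0\}=U_{\pi/2}\q\hbox{and}\q\{H'_\pi>0\}=U_{3\pi/2-k\pi}$$
respectively. They depend only on the parity of $k$. By (3.5.1), $\psi_\te A$ ends in $\{H'_\te<0\}=U_{\pi/2-k\te}$. So $\psi_\pi A$ is the parallel transport $A_k$, by (2.2)(a). By (3.5.1) again, the pair $(\psi_\pi\Lambda,\Lambda)$ deforms to $(\psi_\pi A,B)$ without intersections at infinity. The assertion now follows from (3.5.2), (2.2)(b) and Theorem~(2.7).
\msn
{\bf Lemma~3.6.} {\it Let $d(k)\les\infty$ be the least $i$ with $H^i(J_k,J_k^-)\ne0$. Then $d(2k)\les2d(k)$.}
\msn
{\it Proof.} The group $\Z/2$ acts on $(J_{2k},J_{2k}^-)$ by $t\mapsto-t$. The fixed pair consists of the polynomials $b(t^2)$, and is identified with $(J_k,J_k^-)$. By semialgebraic triangulation, there is a compact invariant pair $(Y,Y^-)\subset(J_{2k},J_{2k}^-)$ whose inclusion is an equivariant homotopy equivalence.
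\sk
For $x\in Y$ and small $\tau>0$, let $x^\pm\in J_k$ be the $k$-jets at $u=0$ of $x(\pm\sqrt{\tau+u})$. Write the even part of $g(x(t))$ as $\gamma(t^2)$. Then $\frac12\bigl(g_k(x^+)+g_k(x^-)\bigr)$ is the coefficient of $u^k$ in $\gamma(\tau+u)$. It tends to $g_{2k}(x)$ as $\tau\to0$, uniformly on $Y$. So, for small $\tau$, we get a map of pairs
$$(Y,Y^-)\to\bigl(J_k\times J_k,\ (J_k^-\times J_k)\cup(J_k\times J_k^-)\bigr),\q\q x\mapsto(x^+,x^-).$$
It is equivariant for the exchange of the factors. On the fixed pair it is homotopic to the diagonal, by letting $\tau\to0$.
\sk
Take $0\ne c\in H^i(J_k,J_k^-)$. Its external Steenrod square is an equivariant class of degree $2i$ on the product. The restriction of this class to the diagonal is $\sum_jw^{i-j}{\rm Sq}^jc\ne0$, where $w$ generates $H^1(B(\Z/2))$. Hence $H^{2i}_{\Z/2}(Y,Y^-)\ne0$. By the Borel spectral sequence, $H^j(Y,Y^-)\ne0$ for some $j\les2i$. This proves the lemma.
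\msn
{\bf 3.7.~Proof of Theorem~(3.1).} By Lemmas~(3.4--6), for any $l\ges0$ and $\ep>0$,
$$d(k)\ges2^{-l}d(2^lk)\ges(\be-\ep)k-2^{-l}C.$$
Let $l\to\infty$, and then $\ep\to0$.
\msn
{\bf 3.8.~Proof of Theorem~2.} We may take $x=0$. If $df(0)\ne0$, all the groups vanish by the half-space argument preceding (3.0.1).
\sk
Suppose next that $0$ is an isolated critical point. Take $g:=\re f$ on $\R^{2n}$. After a linear change of coordinates, its complexification is $\frac12\bigl(f(z)+\overline f(w)\bigr)$, where $\overline f$ has the conjugate coefficients. This has an isolated critical point at $0$. By the Thom-Sebastiani theorem \cite{Sa}, \cite[Theorem~2.2]{MSS}, we have $\be=2\alt_{f,0}$. So (3) follows from Theorem~(3.1) and (3.0.1).
\sk
In general, add to $f$ a generic linear combination of $x_1^m,\dots,x_n^m$ with $m>k$. The critical point becomes isolated, and $f_k$ does not change. The minimal exponent changes by at most $n/m$, see \cite[Proposition~6.6]{MP}. Letting $m\to\infty$, we obtain Theorem~2.
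\bs\bs
\vbox{\centerline{\bf 4. Application to zeta functions}
\bsn
In this section we count jets over finite fields, and prove Theorem~1 and Corollary~1.}
\msn
{\bf Lemma~4.1.} {\it Fix $k\ges1$. There is $C_k$ such that, in sufficiently large characteristic, we have for all $x\in\Sigma(\F_q)$ and $u\in\F_q^*$}
$$q^{-n(k+1)}\,\bigl|\#f_k^{-1}(u)(\F_q)-\#f_k^{-1}(0)(\F_q)\bigr|\les C_k\,q^{-k\al}.$$
\msn
{\it Proof.} Spread out over a localization of ${\mathcal O}_F[1/2]$. Consider
$$\pi:\Sigma\times{\mathbb A}^{nk}\to\Sigma\times{\mathbb A}^1,\q(x,a)\mapsto(x,f_k(a)),$$
and let ${\rm pr}$ be the projection of the target to $\Sigma$. Put ${\mathcal F}:=R\pi_!\Z_2$. Let ${\mathcal C}$ be the mapping fiber of ${\rm pr}^*R{\rm pr}_*{\mathcal F}\to{\mathcal F}$.
\sk
The polynomial $f_k$ is weighted homogeneous. So, over $\C$, the complex ${\mathcal F}$ is locally constant along the punctured lines, and $R{\rm pr}_*{\mathcal F}={\mathcal F}|_{\Sigma\times\{0\}}$. The stalk of ${\mathcal C}$ at $(x,u)$ is thus the mapping fiber of
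$$R\Gamma_c(f_k^{-1}(0))\to R\Gamma_c(f_k^{-1}(u)).
\leqno(4.1.1)$$
For $u\ne0$ this is isomorphic to $R\Gamma_c(\{\re f_k\ges0\})$. By Theorem~2, the reduction of ${\mathcal C}$ modulo $2$ has no cohomology in degrees above $j_0:=2n(k+1)-2k\al$ over $\C$.
\sk
By constructibility and generic base change, this vanishing and the description (4.1.1) persist at almost all primes. By Nakayama's lemma the vanishing holds for ${\mathcal C}$ itself. The stalks have bounded rank, and by \cite{Del} their cohomology in degree $j$ has weights at most $j$. The trace formula then bounds the difference of the point counts by $C_kq^{j_0/2}$. This is the assertion.
\msn
{\bf 4.2.~Proof of Theorem~1.} The primes excluded in Lemma~(4.1) depend on $k$. We show that finitely many $k$ suffice.
\sk
Within the residue class of $x$, let $V_k$ be the volume of $\{{\rm ord}\,f\ges k\}$. Let $V_k(u)$ be the volume of the set where ${\rm ord}\,f=k$ and ${\rm ac}\,f$ reduces to $u\in\F_q^*$. Put
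$$D_k(u):=V_k(u)-V_{k+1},\q T:=q^{-s},\q Q(T):=(1-T)\prod_i(1-q^{-\nu_i}T^{m_i}).$$
We use Denef's formula \cite[Section 3]{Den}, which holds at almost all primes and has the following consequences. First, $Z_x(s,\chi)=0$ unless $\chi$ factors through $\F_q^*$. Second, the above volumes are the same for $L$ and for $\F_q((t))$. Third, $Q(T)\sum_{k\ges1}D_k(u)T^k$ is a polynomial of bounded degree. Since $D_k(u)\in q^{-n(k+1)}\Z$, the coefficients of this polynomial lie in $q^{-c}\Z$ for a constant $c$.
\sk
Consider jets over $\F_q$ along which $f$ has order $j$, where $1\les j<k$. The substitution $t\mapsto t+vt^{k-j+1}$ adds $jvf_j$ to $f_k$. In characteristic greater than $k$, these jets therefore contribute equally to all the fibers of $f_k$. So the left-hand side in Lemma~(4.1) is $|D_k(u)|$.
\sk
Write $Q=Q_+Q_-$, where $Q_+$ is the product of the factors with $\nu_i/m_i\ges\al$. Let $\al'<\al$ be the maximum of $0$ and the remaining ratios $\nu_i/m_i$. Set
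$$\sum_ke_kT^k:=Q_+(T)\sum_{k\ges1}D_k(u)T^k.$$
The coefficient of $T^j$ in $Q_+$ is $O(q^{-j\al})$. So, for each fixed $k$, Lemma~(4.1) gives $|e_k|\les C'_kq^{-k\al}$ in large characteristic. On the other hand, expanding $1/Q_-$ shows that $e_k\in q^{-c-\lfloor k\al'\rfloor}\Z$.
\sk
Choose $k_0>c/(\al-\al')$ exceeding the degree bound above. In sufficiently large characteristic, the last two facts force $e_k=0$ for $k_0\les k\les k_0+\deg Q_-$. The recurrence defined by $Q_-$ then gives $e_k=0$ for all $k\ges k_0$. Thus $Q_+(T)\sum_kD_k(u)T^k$ is a polynomial, for every $x$ and $u$.
\sk
Put ${\mathcal E}_\chi:=\sum_u\chi(u)\sum_{k\ges1}D_k(u)T^k$. If $\chi$ is nontrivial, then ${\mathcal E}_\chi=Z_x(s,\chi)$. If $\chi$ is trivial, then
$${\mathcal E}_1=\sum_{k\ges1}(V_k-qV_{k+1})T^k,\q\q Z_x(s,1)=\sum_{k\ges1}(V_k-V_{k+1})T^k.$$
Since $V_1=q^{-n}$, these imply
$$(T-q)\bigl(Z_x(s,1)-q^{-n}\bigr)=(T-1)\bigl({\mathcal E}_1-q^{1-n}\bigr).$$
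In both cases (1) follows. This finishes the proof of Theorem~1.
\msn
{\bf 4.3.~Proof of Corollary~1.} For $m\ges2$, only the residue classes of critical points of $f$ modulo $p$ contribute to (2). For large $p$, the value of $f$ at such a point is the reduction of a critical value $c\in\Z_p$ of $f$, by Hensel's lemma. Apply Theorem~1 to $f-c$ over $\Q(c)$.
\sk
By Igusa's asymptotic expansion \cite[1.4]{Den}, the contribution of the residue class is, for $m\gg0$, a finite combination of terms $m^jp^{ms_0}$. Here $s_0$ is a pole of $(1-p^{-1-s})^eZ_x(s,\chi)$ for some $\chi$, and $j$ is less than its order, which is at most $n$. This gives (i).
\sk
Finally, a pole of the topological zeta function is, for almost all primes, a pole of the Igusa zeta function over infinitely many unramified extensions, see \cite[Theorem 2.2]{DL}. So (ii) follows from Theorem~1 with $\Sigma=X$, the case of smooth $f^{-1}(0)$ being trivial.

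\end{document}
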